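\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CI}{\mathcal I}
\newcommand{\CT}{\mathcal T}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bl}{\bar\lambda}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tn}{|\!|\!|}

\begin{document}
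\title{Convergence of discretisations of subcritical stochastic PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a general convergence theorem for renormalised lattice approximations of singular
parabolic stochastic PDEs. It holds in the whole subcritical regime, under the usual condition
excluding variance blowup, and up to the explosion time of the limit. The nonlinearity may be
non-polynomial and contain discrete gradients, and the noise need not be Gaussian. We also obtain
a BPHZ theorem for the discrete models of Erhard and Hairer.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Consider a system of stochastic PDEs on the torus of the form
\begin{equation}\label{e:spde}
\partial_t u=\Delta u+F(u,\nabla u,\xi)+\zeta ,
\end{equation}
where $\xi$ and $\zeta$ are white noises. For subcritical equations, the theory of regularity
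structures \cite{H14,BHZ,CH,BCCH} shows that the solutions converge when the noise is mollified,
suitable counterterms are added, and the mollification is removed. The limit is called the BPHZ
solution.

Erhard and Hairer \cite{EH} extended the analytic part of this theory to discretisations. Their
fixed point theorem \cite[Sec.~6]{EH} is conditional. Under a list of assumptions on the small
scales, it bounds the distance between the discrete and the continuous solution by the distance
between the underlying models, plus further error terms. The convergence of the models is left
open, and the nonlinearity may not contain a discrete gradient. For translation invariant
discretisations we remove these restrictions. The following is a special case of our main result.

\begin{theorem}\label{t:intro}
Let \eqref{e:spde} be subcritical and free of variance blowup, in the sense of
Assumption~\ref{a:sub}. Discretise it by a consistent and stable finite difference scheme as in
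Section~\ref{s:schemes}, with continuous time or explicit Euler steps and with i.i.d.\ noise having
moments of all orders. Add the local counterterms \eqref{e:F0}. Then the solutions converge in law to
the BPHZ solution, up to the explosion time of the limit. If the discrete noise consists of the
cell averages of the white noise, they converge in probability at an algebraic rate.
\end{theorem}

The general statement, including the topology, is Theorem~\ref{t:main}. The convergence of the
discrete models is Theorem~\ref{t:model}.

\subsection{Discussion}

Lattice approximations have so far been treated one equation at a time: see \cite{HM,ZZ} for
$\Phi^4_3$, \cite{GP,CM} for KPZ, \cite{EH2} for a parabolic Anderson model and \cite{CS} for
two-dimensional Yang--Mills. The closest result is that of Bruned and Nadeem \cite{BN} on the
space-discretised generalised KPZ equation, which they present as a step towards a general theorem.
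The general BPHZ theorems \cite{CH,HS,BH} concern the continuum, and an adaptation to discrete
models is suggested in \cite{HS}. To our knowledge, no theorem for general equations was available
on the lattice, either for models or for solutions.

Our proof uses the renormalisation group approach of Polchinski \cite{Po}, Kupiainen \cite{Ku} and
Duch \cite{Du}. From \cite{Du} we take the flow equation and the treatment of expectations by Taylor
expansion. The truncated flow with a remainder is due to Duch, Gubinelli and Rinaldi \cite{DGR}, who
use it to obtain uniform lattice bounds for the fractional $\Phi^4_3$ model. Elementary differentials
were brought into this approach by Chandra and Ferdinand \cite{CF}, and its relation to trees and to
BPHZ renormalisation was worked out by Bruned and Minguella \cite{BM}. Mean and fluctuation are
separated as in \cite{LOTT,HS}, and the use of independence at every scale is familiar from
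stochastic homogenisation \cite{AKM}. Very rough equations require the expansion of Da Prato and
Debussche \cite{DPD}, as they do in \cite{BCCH}.

There are three limitations. Unlike the abstract setting of \cite{EH}, ours does not allow irregular
grids. The noise must decompose into pieces with finite range of dependence, so that we do not
treat interacting particle systems. Finally, our rate is not optimal; for the sharp rate for the
mollified KPZ equation see \cite{GHS}. The condition on variances, on the other hand, is already
needed in the continuum \cite{H24}.

\subsection{Strategy}

Let $W^\tau_\lambda$ be the renormalised object attached to a tree $\tau$ when only the scales below
$\lambda$ are kept in the kernels and noises. Its derivative in $\lambda$ is a sum of products of
smaller trees and has range of dependence of order $\lambda$. Its fluctuations at larger scales are
therefore controlled by a moment inequality for independent sums, which replaces both Feynman
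diagrams and cumulants. This argument works in the same way on a lattice and in the continuum.

Everything else is deterministic. A recentred model tested at scale $\lambda$ is a finite sum of
the $W_\lambda$ applied to smooth functions. The same is true of the right hand side of the equation,
up to a remainder which solves a linear equation in $\lambda$. As in \cite{EH}, only crude bounds are
used below the mesh size.

\subsection{Structure of the article}

Section~\ref{s:setting} contains the setting and the main result. Section~\ref{s:stoch} proves the
stochastic estimates. They are applied to models in Section~\ref{s:models} and, independently, to
solutions in Section~\ref{s:fix}. Section~\ref{s:schemes} checks the assumptions for finite
difference schemes.

\subsection{Notation}

Points of $\R^{1+d}$ are written $z=(t,x)$. We fix an integer $s\ge1$ and set $D=s+d$,
$|z|=|t|^{1/s}\vee|x|$, and $|k|=sk_0+k_1+\dots+k_d$ for multiindices. Degrees of polynomials refer to
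this scaling. We write $\one_+$ for the indicator of $\{t\ge0\}$ and $\|\cdot\|_p$ for the norm of
$L^p(\Omega)$. Bounds involving $p$ are meant for every $p<\infty$. The constant $L$ bounds the size of
supports and is increased finitely many times.

For a function $\varphi$ of one or several space-time variables, let
$|\varphi|_\lambda=\max_k\lambda^{|k|}\sup|\partial^k\varphi|$, with at most $r$ derivatives in each
variable. We call $\varphi$ a \emph{test function at scale $\lambda$} if $|\varphi|_\lambda\le1$ and its
first variable is confined to a ball of radius $\lambda$. For a distribution $g$, let
$\|g\|_\lambda=\lambda^{-D}\sup|g(\varphi)|$, the supremum being over such $\varphi$. The norm
$\|g\|'_\lambda\le\|g\|_\lambda$ is defined with $r+1$ in place of $r$. A partition of unity shows that
\begin{equation}\label{e:mono}
\|g\|_\lambda\lesssim\|g\|_\mu\qquad\text{for }\mu\le\lambda .
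\end{equation}
A second subscript restricts these norms: a point $z$ to the ball $B(z,L\lambda)$, an interval $I$ to
$\{t\in I\}$, and a time $T$ to $\{t<T\}$.

\section{The discrete setting}\label{s:setting}

\subsection{Equations and trees}

We regard each argument of the nonlinearity as a separate field. Let $J$ be a finite set,
$F\colon\R^J\to\R^e$ and $\pi\colon J\to\{1,\dots,e\}$. On $[0,T_0]\times\T^d$, with $T_0$ arbitrary,
consider the formal equation
\begin{equation}\label{e:formal}
\phi_j=G_j*\bigl(\one_+F(\phi)\bigr)+Y_j+v_j,\qquad j\in J .
\end{equation}
A kernel with index $j$ always acts on the component $\pi(j)$. The field $Y_j$ is a stationary noise
and $v_j$ carries the initial condition. For \eqref{e:spde} the fields are $u$, $\partial_iu$ and $\xi$,
with kernels $G$, $\partial_iG$ and $0$. We attach to $G_j$ an order $\beta_j\in(0,s]$ and to $Y_j$ a
regularity $\sigma_j\in\R$. We set $D_0=D$ for noise that decorrelates in space-time, and $D_0=d$ for
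noise that decorrelates only in space.

A \emph{tree} $\tau$ is a finite rooted tree, with root $o$, whose vertices may also carry
\emph{legs}. Edges and legs have types in $J$. If $G_j$, respectively $Y_j$, is absent from
\eqref{e:formal}, then edges, respectively legs, of type $j$ are not used. For a vertex $i$, let
$\Upsilon_i$ be the derivative of $F$ with respect to the types of the legs at $i$ and of the edges to
its children. If $i$ is joined to its parent by an edge of type $j$, we only keep the component
$\pi(j)$. We discard all trees for which some $\Upsilon_i$ vanishes identically. The remaining class
is stable under taking subtrees and removing legs. Set
\[
|\tau|=\sum_{\text{edges}}\beta_j+\sum_{\text{legs}}\sigma_j,\qquad
\ell(\tau)=\#\{\text{vertices}\}+\#\{\text{legs}\}.
\]
We write $\bullet$ for the bare vertex and $\Xi_j$ for the vertex with a single leg of type $j$.

\begin{assumption}\label{a:sub}
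There are $\alpha<0$ and $\eta_j\le0$ with $\eta_j<\sigma_j\wedge(\alpha+\beta_j)$ such that:
\begin{enumerate}
\item $F$ is a polynomial in the $\phi_j$ with $\eta_j<0$, whose coefficients are smooth functions of
the other fields, and each of its monomials $\prod\phi_j^{m_j}$ satisfies $\sum m_j\eta_j>\alpha$;
\item every tree other than the $\Xi_j$ satisfies $|\tau|>-D_0/2$.
\end{enumerate}
\end{assumption}

The first item is subcriticality and the second excludes variance blowup. After slightly lowering
$\beta_j$ and $\sigma_j$, we may assume that $|\tau|\notin\Z$ for $\tau\ne\bullet$. Fix
$\kappa\in(0,\frac12)$ so small that $\eta_j+2\kappa<\sigma_j$ and $\sum m_j\eta_j>\alpha+2\kappa$ above.
Summing these inequalities over a tree gives $|\tau|\ge\alpha+2\kappa\ell(\tau)$. Fix an integer
$\ell_*\ge-\alpha/(2\kappa)$, which can be arbitrarily large. Finally, set
\begin{equation}\label{e:regimes}
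(a,\omega_j)=(\alpha,\eta_j)\quad\text{if }\alpha>-s,\qquad
(a,\omega_j)=(\kappa-s,\beta_j-s)\quad\text{if }\alpha\le-s .
\end{equation}
In both cases $-s<a<0$, $\eta_j\le\omega_j\le0$ and $\omega_j<a+\beta_j$.

\subsection{Discretisations}

Let $\eps=2^{-N}$ and $h\in[\eps,2\eps)$ with $1/h$ an integer, and fix $c>0$. Let $\Lambda$ be one of
the groups
\[
ch^s\Z\times h\Z^d,\qquad \R\times h\Z^d,\qquad \R^{1+d},
\]
which correspond to the purely discrete, semidiscrete and continuous cases of \cite{EH}. Integrals
and convolutions are taken with respect to the Haar measure of unit density on $\Lambda$. This also
identifies functions on $\Lambda$ with distributions on $\R^{1+d}$. Unless stated otherwise, the norms
in the next definition use a fixed, sufficiently large number of derivatives.

\begin{definition}\label{d:disc}
A \emph{discretisation} consists of kernels $K_j=\sum_{n=0}^NK_j^{(n)}$ and $G_j=K_j+K_j^{(-1)}$, and of
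spatially periodic random fields $Y_j=\sum_{n=0}^NY_j^{(n)}$ and $v_j$. The pieces with $n<N$ are defined
on $\R^{1+d}$, those with $n=N$ only on $\Lambda$. We require the following, uniformly in $\eps$.
\begin{enumerate}
\item $K_j^{(n)}$ vanishes unless $t>0$ and $|z|\le L2^{-n}$. One has
$|K_j^{(n)}|_{2^{-n}}\lesssim2^{n(D-\beta_j)}$ for $n<N$, and $\int_\Lambda|K_j^{(N)}|\lesssim\eps^{\beta_j}$.
\item The $Y_j^{(n)}$ are centred and jointly stationary under $\Lambda$. The restrictions of
$(Y_j^{(m)})_{j\in J,m\ge n}$ to two sets at distance more than $L2^{-n}$ are independent. The distance
is measured in $\R\times\T^d$ if $D_0=D$, and after projection to $\T^d$ if $D_0=d$.
\item For all $z$ and all test functions $\varphi$ at scale $\lambda\in[2^{-n},1]$ with $r=1$,
\begin{equation}\label{e:noise}
\bigl\||Y_j^{(n)}|_{2^{-n},z}\bigr\|_p\lesssim2^{-n\sigma_j},\qquad
\lambda^{-D}\|Y_j^{(n)}(\varphi)\|_p\lesssim(2^n\lambda)^{-\kappa}\lambda^{\sigma_j}.
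\end{equation}
For $n=N$ the first norm involves no derivatives. Both bounds remain true if $\sigma_j$ is slightly
increased.
\item $v_j$ vanishes for $t<0$. For a tight family of random constants $M$, one has
$|v_j|\le M\eps^{\omega_j}$ on $\Lambda$ and $|v_j|_{\lambda,(L\lambda^s,T_0)}\le M\lambda^{\omega_j}$ for
$\lambda\in[\eps,1]$.
\end{enumerate}
\end{definition}

\emph{Continuum data} are defined in the same way, with $N=\infty$, $\eps=0$, $\Lambda=\R^{1+d}$, and
without the first bound on $v_j$. We call them \emph{smooth} if only finitely many $Y_j^{(n)}$ are
non-zero. Mollifying the noise at scale $2^{-m}$ and merging the pieces with $n\ge m$ produces smooth
data, which satisfy the definition uniformly in $m$ by \eqref{e:noise}. An \emph{approximation} is
either a discretisation or a set of smooth data.

A sequence of approximations \emph{converges} to continuum data if $\eps\to0$ and each $K_j^{(n)}$, each
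$Y_j^{(n)}$ and $v_j|_{t>0}$ converge in probability, locally uniformly together with their
derivatives. The convergence is \emph{algebraic} if, for some $\theta,C>0$, the errors are
$O(\eps^\theta2^{Cn})$ in $L^p$, respectively $O(\eps^\theta t^{-C})$ for $v_j$ on $[t,T_0]$. By
Skorokhod's theorem, joint convergence in law reduces to convergence in probability.

\subsection{Renormalisation and the main result}

For $\lambda\in[0,1]$ define $K_{j,\lambda}$ by $K_{j,0}=0$, by $K_{j,2^{-n}}=\sum_{m\ge n}K_j^{(m)}$ for
$0\le n\le N$, and by linear interpolation in between. Define $Y_{j,\lambda}$ likewise. A dot denotes
the right derivative in $\lambda$. Let $\nabla^k$ be the backward difference quotients with steps
$(ch^s,h,\dots,h)$ if $\eps>0$, and $\nabla^k=\partial^k$ if $\eps=0$.

Let $\varphi$ have one variable $z_i$ for each vertex of $\tau$, the first being $z_o$. Set
$C^\bullet(\varphi)=\int_\Lambda\varphi$ and, for $\tau\ne\bullet$,
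\[
C^\tau(\varphi)=\sum_{|k|<-|\tau|}c(\tau,k)\int_\Lambda(\nabla^k\varphi)(z,\dots,z)\,dz,
\qquad k=(k_i)_{i\ne o},
\]
with constants $c(\tau,k)$ to be chosen. Deleting a set $A$ of edges and legs splits $\tau$ into
subtrees $\tau'$, and we define
\begin{equation}\label{e:W}
W_\lambda^\tau(\varphi)=\sum_A\Bigl(\bigotimes_{\tau'}C^{\tau'}\Bigr)
\Bigl(\varphi\prod_{\text{edges in }A}K_{j,\lambda}(z_i-z_{i'})\prod_{\text{legs in }A}Y_{j,\lambda}(z_i)\Bigr).
\end{equation}
Here $i'$ is the child of $i$. The integrals are performed from the leaves to the root, so that for
$\eps=0$ all derivatives act on smooth functions. Omitting the last integral defines a function
$W_\lambda^\tau[\varphi]$ on $\Lambda$. Its value at $z$ only involves $z_o=z$ and points $z_i$ which lie
within distance $L(\lambda\vee\eps)$ of $z$ and not in its future.

The constants are fixed by the BPHZ condition
\begin{equation}\label{e:bphz}
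\E\,W_1^\tau[q](0)=0\quad\text{for all polynomials $q$ of degree less than }-|\tau| .
\end{equation}
This determines them recursively, since $W_1^\tau-C^\tau$ involves only smaller trees and the matrix
$(\nabla^kz^l)(0)$ is triangular and invertible. Now set
\begin{equation}\label{e:Flambda}
F_\lambda[\phi]=\sum_{\ell(\tau)\le\ell_*}F_\lambda^\tau[\phi],\qquad
F_\lambda^\tau[\phi]=\frac1{|\Aut\tau|}W_\lambda^\tau\Bigl[\bigotimes_i\Upsilon_i(\phi)\Bigr],
\end{equation}
where automorphisms may also permute legs. At $\lambda=0$ this is the renormalised nonlinearity
\begin{equation}\label{e:F0}
F_0[\phi]=F(\phi)+\sum_{|\tau|+|k|<0}\frac{c(\tau,k)}{|\Aut\tau|}\prod_i\nabla^{k_i}\Upsilon_i(\phi).
\end{equation}
Let $f^\circ=0$ if $\alpha>-s$ and $f^\circ=F_1[0]$ otherwise. The renormalised equation is
\begin{equation}\label{e:eq}
g=\one_+\bigl(F_0[\phi]-f^\circ\bigr),\qquad \phi_j=G_j*g+K_j*f^\circ+Y_j+v_j .
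\end{equation}
Thus, if $\alpha\le-s$, the initial condition is a perturbation of an explicit stationary field. For
$\eps>0$, \eqref{e:eq} is a Volterra equation with integrable kernel and locally Lipschitz
nonlinearity. It has a unique locally bounded solution, which can be continued as long as it is
bounded.

\begin{remark}\label{r:bhz}
For $\eps=0$, expanding the derivatives in \eqref{e:W} by the Leibniz rule gives the extraction and
contraction formula of \cite{BHZ}, and \eqref{e:bphz} is the condition that characterises the BPHZ
renormalisation in \cite[Thm~6.18]{BHZ}. Accordingly, \eqref{e:F0} is then the renormalised
nonlinearity of \cite{BCCH}. For $\Phi^4_3$, the vertex with two legs and the pair of such vertices
have $2$ and $4$ automorphisms, and give the familiar counterterm $(3C_1-9C_2)u$.
\end{remark}

We measure $g$ in the $\mathcal C^a$ norm above scale $\eps$,
\[
[g]_T=\sup_{\eps\le\lambda\le1}\lambda^{-a}\|g\|'_{\lambda,T}.
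\]
For smooth data, a \emph{classical solution} on $[0,T)$ is a solution of \eqref{e:eq} which is smooth
for $t>0$ and has $[g]_{T'}<\infty$ for all $T'<T$.

\begin{theorem}\label{t:main}
Let Assumption~\ref{a:sub} hold and let a sequence of discretisations converge to continuum data.
Then there are a random time $T_*\in(0,T_0]$ and a random distribution $g$ on $\{t<T_*\}$, depending
only on the continuum data, with the following properties.
\begin{enumerate}
\item For every random $T<T_*$, the solution $g^\eps$ of \eqref{e:eq} exists up to time $T$ with
probability tending to one, and $[g^\eps-g]_T\to0$ in probability. If the data converge
algebraically, then $\eps^{-\theta}[g^\eps-g]_T\to0$ in probability for some $\theta>0$.
\item Either $T_*=T_0$, or $[g]_T\to\infty$ as $T\uparrow T_*$, the norm being taken with $\eps=0$.
\item The classical solutions for the mollified noises converge to $g$ in probability on every interval
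$[0,T)$, $T<T_*$, on which they exist. That is, $g$ is the BPHZ solution.
\end{enumerate}
\end{theorem}

Summing over the pieces of $G_j$ shows that $G_j*g^\eps$ then converges as a distribution, and
uniformly if $a+\beta_j>0$. The other terms of $\phi_j$ are explicit.

\section{Stochastic estimates}\label{s:stoch}

From now on, trees satisfy $\ell(\tau)\le\ell_*$. Cutting an edge $(i,i')$ splits $\tau$ into two trees
$\tau'\ni i$ and $\tau''\ni i'$, and removing a leg leaves one tree $\tau'$. Differentiating \eqref{e:W}
gives the flow equation
\begin{equation}\label{e:flow}
\dot W_\lambda^\tau=\sum_{\text{edges}}\dot K_{j,\lambda}(z_i-z_{i'})\,W_\lambda^{\tau'}\otimes W_\lambda^{\tau''}
+\sum_{\text{legs}}\dot Y_{j,\lambda}(z_i)\,W_\lambda^{\tau'} .
\end{equation}

\begin{proposition}\label{p:stoch}
For $r$ large enough, uniformly over approximations, $z\in\R^{1+d}$ and $\lambda\in[\eps,1]$,
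\begin{equation}\label{e:stoch}
\bigl\|\|W_\lambda^\tau\|_{\lambda,z}\bigr\|_p+\lambda\bigl\|\|\dot W_\lambda^\tau\|_{\lambda,z}\bigr\|_p\lesssim\lambda^{|\tau|},
\end{equation}
and $|c(\tau,k)|\lesssim\eps^{|\tau|+|k|}$ if $\eps>0$. Along a convergent sequence of approximations,
$W_\lambda^\tau$ and $\dot W_\lambda^\tau$ converge in these norms, locally uniformly in $z$ and $\lambda>0$,
to limits depending only on the continuum data. In the algebraic case the errors are
$O(\eps^\theta\lambda^{-C})$ for some $\theta,C>0$.
\end{proposition}

Fix a tree $\tau$ other than $\bullet$ and the $\Xi_j$. Let $m=\lfloor-|\tau|\rfloor\vee(-1)$, and let
$Q\varphi$ be the Taylor polynomial of degree $m$ of $\varphi$ in the variables $(z_i)_{i\ne o}$ around
$z_o$, with $Q=0$ if $m=-1$. By Assumption~\ref{a:sub},
\[
b:=(D_0/2)\wedge(m+1)>-|\tau| .
\]

\begin{lemma}\label{l:key}
Let $\mu,\lambda\in[\eps,1]$, let $X$ be $W_\mu^\tau$ or $\dot W_\mu^\tau$, and let $p\ge2$. Suppose that
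$\sup_z\|\|X\|_{\mu,z}\|_p\le B$. After increasing $r$, every deterministic test function $\varphi$ at
scale $\lambda$ satisfies
\begin{align}
\lambda^{-D}\|X(\varphi)-\E X(Q\varphi)\|_p&\lesssim B(\mu/\lambda)^b&&\text{if }\mu\le\lambda,\label{e:key1}\\
\lambda^{-D}|\E X(Q\varphi)|&\lesssim B\textstyle\sum_{l=0}^m(\mu/\lambda)^l&&\text{if }\mu\ge\lambda.\label{e:key2}
\end{align}
Moreover, for $q_k=\prod_{i\ne o}(z_i-z_o)^{k_i}$, the function $\E X[q_k]$ is a constant of size
$O(B\mu^{|k|})$.
\end{lemma}

\begin{proof}
Let $\mu\le\lambda$. A partition of unity in $z_o$ writes $X(\varphi)$ as a sum of $O((\lambda/\mu)^D)$ terms
with $L^p$ norm $O(B\mu^D)$. Each depends only on the pieces $Y_j^{(n)}$ with $2^{-n}\le2\mu$ in a ball of
radius $L\mu$. If $D_0=d$, we merge the terms with the same spatial position. In either case we are left
with $\mathcal N=O((\lambda/\mu)^{D_0})$ terms of size $O(B\lambda^D/\mathcal N)$, which split into
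boundedly many families of independent variables. The Marcinkiewicz--Zygmund inequality
$\|\sum X_i\|_p^2\lesssim\sum\|X_i\|_p^2$ for independent centred variables yields
\[
\lambda^{-D}\|X(\varphi)-\E X(\varphi)\|_p\lesssim B(\mu/\lambda)^{D_0/2}.
\]
On the set $\{|z_i-z_o|\le L\mu\}$, which is all that $X$ sees, Taylor's formula gives
$|\varphi-Q\varphi|_\mu\lesssim(\mu/\lambda)^{m+1}$. The same partition of unity then shows that
$\lambda^{-D}|\E X(\varphi-Q\varphi)|\lesssim B(\mu/\lambda)^{m+1}$, and \eqref{e:key1} follows.

The function $\E X[q_k]$ is constant by stationarity. Testing it against a positive bump at scale
$\mu$ centred on $\Lambda$ gives the stated size. Since $Q\varphi=\sum_{|k|\le m}\psi_k(z_o)q_k$ with
$\int_\Lambda|\psi_k|\lesssim\lambda^{D-|k|}$, we obtain \eqref{e:key2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:stoch}]
It suffices to prove bounds for deterministic test functions. Indeed, after a cutoff to a box of size
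$L\lambda$, a test function can be expanded in a Fourier series. If $r$ is increased by a fixed amount,
the coefficients decay fast enough for the triangle inequality to bring the supremum inside the
$L^p$ norm.

The distribution $W_\lambda^\bullet$ is the Haar measure, which differs from Lebesgue measure by
$O(\eps/\lambda)$ in $\|\cdot\|_\lambda$. For $\Xi_j$ the counterterm vanishes and
$W_\lambda^{\Xi_j}=Y_{j,\lambda}$, so all claims follow by summing \eqref{e:noise}. For the other trees
we use induction on $\ell(\tau)$.

For $\mu\ge\eps$ we have $|\dot K_{j,\mu}|_\mu\lesssim\mu^{\beta_j-D-1}$. Apply the two factors of an edge
term in \eqref{e:flow} one after the other, and use H\"older's inequality. This bounds its norm by
$\mu^{-D}\mu^{D+|\tau'|}\mu^{D+|\tau''|}\mu^{\beta_j-D-1}=\mu^{|\tau|-1}$. A leg term is bounded by
$\mu^{\sigma_j-1+|\tau'|}=\mu^{|\tau|-1}$. This proves \eqref{e:stoch} for $\dot W^\tau$.

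Let $\eps>0$. Only the constants of smaller trees appear in $W_\eps^\tau-C^\tau$. By \eqref{e:W}, its
local operator norm for the supremum norms is therefore $O(\eps^{|\tau|})$ in $L^p$. For $|k|\le m$,
\eqref{e:bphz} and Lemma~\ref{l:key} give
\[
|C^\tau[q_k](0)|=\Bigl|\E(W_\eps^\tau-C^\tau)[q_k](0)+\int_\eps^1\E\dot W_\mu^\tau[q_k](0)\,d\mu\Bigr|
\lesssim\eps^{|\tau|+|k|}.
\]
The bound on $c(\tau,k)$ follows by scaling and triangularity. Hence \eqref{e:stoch} holds at
$\lambda=\eps$.

By \eqref{e:bphz} and stationarity, $\E W_1^\tau(Q\varphi)=0$. For $\eps\le\delta\le\lambda$ we deduce that
\begin{equation}\label{e:rep}
\begin{aligned}
W_\lambda^\tau(\varphi)={}&\bigl(W_\delta^\tau(\varphi)-\E W_\delta^\tau(Q\varphi)\bigr)
+\int_\delta^\lambda\bigl(\dot W_\mu^\tau(\varphi)-\E\dot W_\mu^\tau(Q\varphi)\bigr)\,d\mu\\
&-\int_\lambda^1\E\dot W_\mu^\tau(Q\varphi)\,d\mu .
\end{aligned}
\end{equation}
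Take $\delta=\eps$. If $\eps=0$, the first term is $C^\tau(\varphi-Q\varphi)=0$. Lemma~\ref{l:key} bounds
$\lambda^{-D}\|W_\lambda^\tau(\varphi)\|_p$ by a multiple of
\[
\eps^{|\tau|+b}\lambda^{-b}+\int_\eps^\lambda\mu^{|\tau|-1}(\mu/\lambda)^b\,d\mu
+\sum_{l=0}^m\int_\lambda^1\mu^{|\tau|-1}(\mu/\lambda)^l\,d\mu\lesssim\lambda^{|\tau|},
\]
because $|\tau|+l<0<|\tau|+b$. This proves \eqref{e:stoch}.

We turn to convergence. For $\dot W^\tau$ it follows from \eqref{e:flow} and the induction hypothesis,
convergence in probability being upgraded to $L^p$ by the uniform moment bounds. For two
approximations and $\eps\vee\bar\eps\le\delta\le\lambda$, subtract the two identities \eqref{e:rep} and
bound their first terms separately by \eqref{e:key1}. This gives
\[
\bigl\|\|W_\lambda^\tau-\bar W_\lambda^\tau\|_{\lambda,z}\bigr\|_p\lesssim\delta^{|\tau|+b}\lambda^{-b}
+\delta^{-C}\sup_{\mu\ge\delta,\ |z'-z|\le L}\bigl\|\|\dot W_\mu^\tau-\dot{\bar W}{}_\mu^\tau\|_{\mu,z'}\bigr\|_p .
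\]
So the sequence is Cauchy, and interlacing two sequences shows that the limit is unique. In the
algebraic case, choose $\delta$ to be a small power of $\eps$ and use \eqref{e:stoch} when $\lambda<\delta$.
\end{proof}

We now fix $r$ and pass to pathwise bounds. Write $\bl=\lambda\vee\eps$. \emph{For $\lambda<\eps$, we let
$|\cdot|_\lambda$, $\|\cdot\|_\lambda$ and $\|\cdot\|'_\lambda$ denote the supremum norm on $\Lambda$, and
$\|W_\lambda^\tau\|_\lambda$ the corresponding operator norm.}

We say that a realisation $\bZ=(K,Y,v,W)$ has \emph{size} at most $M$ if the fourth item of
Definition~\ref{d:disc} holds with this $M$ and, on a large fixed time interval,
\begin{equation}\label{e:size}
\|W_\lambda^\tau\|_\lambda\le M\bl^{|\tau|},\qquad|\dot Y_{j,\lambda}|_\lambda\le M\bl^{\sigma_j-1},\qquad\lambda\le1 .
\end{equation}
We call $\bZ$ and $\bar\bZ$ \emph{$\delta$-close} if $\eps\vee\bar\eps\le\delta$ and if, at all scales
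$\lambda\ge\delta$, their difference satisfies these bounds and the bounds on the kernels with constant
$\delta$.

\begin{lemma}\label{l:path}
The best constant in \eqref{e:size} has moments bounded uniformly over approximations. Along a
convergent sequence with limit $\bZ$ there are $\delta\to0$ such that the approximations are
$\delta$-close to $\bZ$ with probability tending to one. In the algebraic case one can take
$\delta=\eps^\theta$.
\end{lemma}

\begin{proof}
Trees without legs are deterministic. For the others, apply Proposition~\ref{p:stoch} with slightly
larger $\sigma_j$, which does not change the counterterms. For large $p$, the power of $\lambda$ gained in
this way pays for a union bound over the dyadic $\lambda$ and over $O(\lambda^{-D})$ points $z$. The
intermediate values of $\lambda$ are reached by integrating $\dot W$, and $\lambda<\eps$ is covered by
\eqref{e:W}. The same union bound over $\lambda\ge\delta$ applies to differences and costs a power of
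$\delta^{-1}$.
\end{proof}

\section{The BPHZ theorem for discrete models}\label{s:models}

In this section, trees are decorated by a multiindex $k_i$ at each vertex, and $\sum|k_i|$ is added to
their degree. Let $\CT$ be their span. Each of them is a product $X^k\prod\fp$, where every $\fp$ is a
leg $\Xi_j$ or a planted tree $\CI_j\tau'$. Set $\mathbf\Pi\tau=W_1^\tau[\prod z_i^{k_i}]$. By
\eqref{e:bphz}, stationarity and induction, the counterterms of planted trees vanish. Hence
$\mathbf\Pi\CI_j\tau=K_j*\mathbf\Pi\tau$.

We recentre in the usual way. Define multiplicative maps $A_z$ recursively by
\[
A_zX=X-z,\qquad A_z\Xi_j=\Xi_j-(P_z\Xi_j)(X),\qquad A_z\CI_j\tau=\CI_jA_z\tau-(P_z\CI_j\tau)(X),
\]
and set $\Pi_z=\mathbf\Pi A_z$ and $\Gamma_{yz}=A_y^{-1}A_z$. To define the polynomials $P_z\fp$, put
$\Psi_z^n\Xi_j=Y_j^{(n)}$ and $\Psi_z^n\CI_j\tau=K_j^{(n)}*\Pi_z\tau$. Then $P_z\fp$ is the sum over
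$0\le n\le N$ of the Taylor polynomials of $\Psi_z^n\fp$ at $z$ of degree less than $|\fp|$. For $n=N$ we
first replace $\Psi_z^N\fp$ by a constant, its value at a point of $\Lambda$ closest to $z$. The
structure group consists of the multiplicative maps $\Gamma$ which translate $X$ and for which
$\Gamma\Xi_j-\Xi_j$ and $\Gamma\CI_j\tau-\CI_j\Gamma\tau$ are polynomials of lower degree.

By Remark~\ref{r:bhz}, for smooth data this is the BPHZ model of \cite{BHZ}, with noises of positive
degree treated as in \cite{HS}. The BPHZ model of continuum data is by definition its limit under
mollification.

\begin{theorem}\label{t:model}
Let Assumption~\ref{a:sub} hold. For every decorated tree $\tau$ and every compact set there is a random
constant $C$, with moments bounded uniformly in $\eps$, such that
\begin{equation}\label{e:model}
\begin{gathered}
\|\Pi_z\tau\|_{\lambda,z}\le C\lambda^{|\tau|},\qquad
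\sup_{\Lambda\cap B(z,L\eps)}|\Pi_z\tau|\le C\eps^{|\tau|},\\
\|\Gamma_{yz}\tau\|_\gamma\le C(|y-z|\vee\eps)^{|\tau|-\gamma},
\end{gathered}
\end{equation}
for $y,z$ in that set, $|y-z|\le1$, $\lambda\in[\eps,1]$ and $\gamma<|\tau|$. The last norm is that of the
component of degree $\gamma$. Thus $(\Pi,\Gamma)$ is a discrete model in the sense of \cite[Sec.~2]{EH}.

Along a convergent sequence of discretisations, these models converge to the BPHZ model: for every
$\theta>0$, the differences satisfy the first and third bound with $|\tau|-\theta$ in place of $|\tau|$,
and with a constant tending to zero in $L^p$.
\end{theorem}

\begin{proof}
The algebraic identities hold by construction. For dyadic $\lambda\in[\eps,1]$, consider the smooth
functions
\[
U_{z,\lambda}\fp=\sum_{2^{-n}>\lambda}\Psi_z^n\fp-P_z\fp .
\]
We claim that
\begin{equation}\label{e:expand}
\Pi_z\tau=\sum_{\tau'}W_\lambda^{\tau'}\Bigl[\prod_{i\in\tau'}(z_i-z)^{k_i}\prod_{\fp\text{ at }i}(U_{z,\lambda}\fp)(z_i)\Bigr].
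\end{equation}
Here $\tau'$ runs over the subtrees containing the root, with any subset of their legs, and $\fp$ over
the legs and planted trees removed at $i$. To see this, expand $A_z\tau$, and write
$K_j=K_{j,\lambda}+(K_j-K_{j,\lambda})$ in \eqref{e:W}, and likewise for $Y_j$. Each edge or leg then
belongs to a counterterm, carries small scales, carries large scales, or has been replaced by
$-P_z\fp$. Let $\tau'$ be the component of the root formed by the first two kinds. At its boundary, the
last two kinds add up to $U_{z,\lambda}\fp$.

We prove \eqref{e:model} for every $L$, by induction on $\ell(\tau)$. All constants below are polynomial
in the constant of \eqref{e:size}. The induction hypothesis gives
$|\Psi_z^n\fp|_{2^{-n},z}\lesssim2^{-n|\fp|}$, without derivatives if $n=N$. Let $l$ be the smallest
non-negative integer larger than $|\fp|\notin\Z$. Estimating the Taylor remainders for $2^{-n}>\lambda$
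and the Taylor polynomials for $2^{-n}\le\lambda$, we find
\begin{equation}\label{e:U}
|U_{z,\lambda}\fp|_{\lambda,z}\lesssim\sum_{2^{-n}>\lambda}2^{-n|\fp|}(2^n\lambda)^l
+\sum_{2^{-n}\le\lambda}\sum_{|k|<|\fp|}2^{-n|\fp|}(2^n\lambda)^{|k|}\lesssim\lambda^{|\fp|}.
\end{equation}
Inserting this and \eqref{e:size} into \eqref{e:expand} gives the first bound. The second follows by
taking $\lambda=\eps$ and using the operator norm of $W_\eps^{\tau'}$ for the supremum norms.

By multiplicativity, it suffices to prove the third bound for legs and planted trees. One has
$\Gamma_{yz}\CI_j\tau=\CI_j\Gamma_{yz}\tau+q(X+y)$ with the polynomial
\[
q=P_y\CI_j\Gamma_{yz}\tau-P_z\CI_j\tau=U_{z,\lambda}\CI_j\tau-U_{y,\lambda}\CI_j\Gamma_{yz}\tau .
\]
Choose $\lambda$ comparable to $|y-z|\vee\eps$. By \eqref{e:U} and induction,
$|\partial^kq(y)|\lesssim\lambda^{|\CI_j\tau|-|k|}$, as required. Legs are treated in the same way.

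Finally, each coefficient of $P_z\fp$ is a geometrically dominated sum over $n$, whose terms converge
locally uniformly in $z$ by induction. So $A_z$ and $\Gamma_{yz}$ converge. Since $W_1$ converges, so does
$\Pi_z$ at every fixed scale. Scales below $\delta$ contribute $O(\delta^\theta)$ by \eqref{e:model}. The
argument applies equally to the mollified data, which identifies the limit.
\end{proof}

\section{A convergence theorem for solutions}\label{s:fix}

In this section we fix realisations of approximations of size at most $M$. Constants may depend
on $M$. For a solution $g$ of \eqref{e:eq}, set
\[
\phi^\circ_{j,\lambda}=(K_j-K_{j,\lambda})*f^\circ+Y_j-Y_{j,\lambda},\qquad
w_{j,\lambda}=(G_j-K_{j,\lambda})*g+v_j ,
\]
so that $\phi=\phi_0^\circ+w_0$. With $F_\lambda$ and its derivatives evaluated at $\phi_\lambda^\circ+w$,
define
\begin{gather*}
\CF_\lambda[w]=F_\lambda-f^\circ,\qquad\CL_\lambda[w]R=DF_\lambda(\dot K_\lambda*R),\\
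\CH_\lambda[w]=DF_\lambda(\dot K_\lambda*F_\lambda+\dot Y_\lambda)-\dot F_\lambda .
\end{gather*}
By the chain rule, the remainder $R_\lambda=g-\CF_\lambda[w_\lambda]$ satisfies
\begin{equation}\label{e:R}
\dot R_\lambda=\CH_\lambda[w_\lambda]+\CL_\lambda[w_\lambda]R_\lambda,\qquad R_0=0\ \text{ on }\{t\ge0\}.
\end{equation}

\subsection{Power counting}

\begin{lemma}\label{l:force}
Let $I=(t,T)$ and $I'=(t-L\bl^s,T)$. If $|w_j|_{\lambda,I'}\lesssim\bl^{\omega_j}$ for all $j$, then
\begin{gather*}
\|\CF_\lambda[w]\|_{\lambda,I}\lesssim\bl^{a+\kappa},\qquad
\|\CH_\lambda[w]\|_{\lambda,I}\lesssim\bl^{2\kappa-1},\qquad
\|\CL_\lambda[w]R\|_{\lambda,I}\lesssim\bl^{2\kappa-1}\|R\|'_{\lambda,I'} .
\end{gather*}
If $\alpha>-s$, the first exponent improves to $a+2\kappa$. If $w$ is replaced by another such $\bar w$, the
differences satisfy these bounds with an extra factor
$\max_j\bl^{-\omega_j}|w_j-\bar w_j|_{\lambda,I'}$. If $\bZ$ is replaced by a $\delta$-close $\bar\bZ$ and
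$\lambda\ge\delta$, they satisfy them with an extra factor $\delta$.
\end{lemma}

\begin{proof}
All operators involved are non-anticipative and have range $O(\bl)$. For $\lambda\ge\eps$ we may
therefore extend their arguments past time $T$ by a higher order reflection, and we omit the
intervals from the notation.

Suppose that $|\phi_j|_\lambda\lesssim\bl^{\eta_j}$. Then $|\Upsilon_i(\phi)|_\lambda\lesssim
\bl^{\alpha+2\kappa-\sum\eta_j}$, the sum being over the derivatives in $\Upsilon_i$. Each edge satisfies
$\alpha+\beta_j-\eta_j>0$ and each leg satisfies $\sigma_j-\eta_j>2\kappa$. So \eqref{e:size} gives, for
every $n\ge0$,
\begin{equation}\label{e:power}
\|D^nF_\lambda^\tau[\phi](\psi^1,\dots,\psi^n)\|_\lambda\lesssim\bl^{\alpha+2\kappa\ell(\tau)}
\prod_{l\le n}\max_j\bl^{-\eta_j}|\psi_j^l|_\lambda .
\end{equation}
We also have
\begin{equation}\label{e:conv}
|\dot K_{j,\lambda}*R|_\lambda\lesssim\bl^{\beta_j-1}\|R\|'_\lambda,\qquad
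\int_\lambda^1\bar\mu^{\gamma-1}d\mu\lesssim\bl^{\gamma'}\quad\text{if }\gamma'<\gamma,\ \gamma'\le0 .
\end{equation}

\emph{The bound on $\CF$.} If $\alpha>-s$, then \eqref{e:conv} gives
$|\phi^\circ_{j,\lambda}|_\lambda\lesssim\bl^{\eta_j}$, and \eqref{e:power} applies directly.

Let $\alpha\le-s$ and $\gamma=-s-\alpha$. Then $\eta_j+\gamma<\omega_j\le0$ for all $j$, so $F$ is a
polynomial. For $\ell\le\ell_*$ put
\[
f^{(\ell)}=\sum_{\ell(\tau)=\ell}F_1^\tau[0],\qquad
\phi_\lambda^{(\ell)}=(K-K_\lambda)*f^{(\ell)}+\one_{\ell=1}(Y-Y_\lambda).
\]
Expand $F_\lambda[\sum_\ell\phi_\lambda^{(\ell)}+w]$ into multilinear terms. Give $\phi^{(\ell)}$ the order
$\ell$ and $w$ the order $\infty$. The order of a term is $\ell(\tau)$ plus the orders of its arguments.

For $\ell\le\ell_*$, the terms of order $\ell$ add up to $f^{(\ell)}$. Indeed, let $R_\lambda^{(\ell)}$ be the
difference, which vanishes at $\lambda=1$. As shown below, $\CH$ contains only terms of order larger than
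$\ell_*$. The computation leading to \eqref{e:R} thus shows that $\dot R_\lambda^{(\ell)}$ is linear in the
$R_\lambda^{(\ell')}$ with $\ell'<\ell$, and $R^{(\ell)}=0$ follows by induction.

We claim that each term of order $\ell$ is $O(\bl^{(\alpha+2\kappa\ell)\wedge(2\kappa-s)})$ in
$\|\cdot\|_\lambda$, and that
\[
|\phi_{j,\lambda}^{(\ell)}|_\lambda\lesssim\bl^{\eta_j+(2\kappa\ell)\wedge\gamma}.
\]
Note that $w$ satisfies the second bound with $\ell=\infty$. By \eqref{e:power}, the second bound for the
arguments of a term implies the first bound for that term. The first bound at order $\ell$ controls
$f^{(\ell)}$, and so implies the second at order $\ell$ by \eqref{e:conv}. The claim follows by induction.
In particular $|\phi^\circ_{j,\lambda}|_\lambda\lesssim\bl^{\eta_j}$. Moreover, $\CF_\lambda[w]$ is the sum of
the terms of order larger than $\ell_*$, each of which is $O(\bl^{2\kappa-s})=O(\bl^{a+\kappa})$.

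\emph{The bounds on $\CL$ and $\CH$.} The first follows from \eqref{e:power}, \eqref{e:conv} and
$\eta_j<\alpha+\beta_j$. Next, $DF_\lambda(\dot K_\lambda*F_\lambda+\dot Y_\lambda)$ is a sum over all ways of
attaching a tree or a leg to a vertex of another tree. Attaching is the inverse of the cutting in
\eqref{e:flow}. The automorphism group of a tree with a marked edge is the product of those of its
two parts, the attachment vertex being marked, and similarly for a marked leg. By the
orbit--stabiliser formula, the terms for which the resulting tree has $\ell\le\ell_*$ therefore add up to
$\dot F_\lambda$. By \eqref{e:power} and \eqref{e:conv}, each of the others is
$O(\bl^{\alpha+2\kappa(\ell_*+1)-1})=O(\bl^{2\kappa-1})$.

\emph{Differences.} Every term above is multilinear in $W$, $K$, $Y$ and the $\Upsilon_i(\phi)$, and
involves only scales at least $\lambda$. The remaining claims follow by changing one factor at a time and
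using \eqref{e:power} with one more derivative.
\end{proof}

If $[g]_T\le M$, then \eqref{e:conv} and $\omega_j<a+\beta_j$ imply
\begin{equation}\label{e:w}
|w_{j,\lambda}|_{\lambda,(L\lambda^s,T)}\lesssim\lambda^{\omega_j}\quad(\eps\le\lambda\le1),\qquad
\sup_{t<T}|w_{j,\eps}|\lesssim\eps^{\omega_j}\quad(\eps>0).
\end{equation}
The next lemma contains all that we need from the scales below $\eps$.

\begin{lemma}\label{l:small}
Let $0<\eps\le\eps_0(M)$ and let $g$ solve \eqref{e:eq} on $[0,T)$ with $[g]_T\le M$. Then $g$ does not
explode at time $T$ and, after increasing $L$,
\begin{equation}\label{e:small}
\|g\|_{\eps,T}\lesssim\eps^{a+\kappa},\qquad\|R_\eps\|_{\eps,(L\eps^s,T)}\lesssim\eps^\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Keep $w_\eps$ fixed and consider the map $\tilde g\mapsto\one_+\CF_0[w_\eps+K_\eps*\tilde g]$ on the ball
$\sup_{t<T}|\tilde g|\le\eps^a$. There $|K_{j,\eps}*\tilde g|\lesssim\eps^{a+\beta_j}\le\eps^{\omega_j}$. By
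Lemma~\ref{l:force}, the map is bounded by $C\eps^{a+\kappa}$ and has Lipschitz constant $C\eps^\kappa$. For
small $\eps$ it has a fixed point, which equals $g$ by uniqueness for Volterra equations. Hence
$\sup_{t<T}|g|\lesssim\eps^{a+\kappa}$.

Let $S(t)$ be the supremum of $|R_\lambda|$ over $\lambda\le\eps$ and over times in $(t,T)$. Then
$S\lesssim\eps^a$, and integrating \eqref{e:R} gives $S(t)\lesssim\eps^{2\kappa}(1+S(t-L\eps^s))$ for
$t\ge L\eps^s$. Finitely many iterations give the second bound, with $\eps^{2\kappa}$ in place of
$\eps^\kappa$.
\end{proof}

\subsection{A priori bounds and stability}

From now on $L$ is fixed. Since \eqref{e:R} is not local in time, we need a weighted form of
Gronwall's lemma.

\begin{lemma}\label{l:gron}
Let $\eps\le\delta\le\lambda\le1$ and $I=(t_0,T)$. Let $(R_\mu)_{\delta\le\mu\le\lambda}$ be distributions with
$\sup_\mu\|R_\mu\|'_{\mu,I}<\infty$ such that, for $t\ge t_0+L\mu^s$,
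\begin{gather*}
\|R_\mu\|'_{\mu,I}\lesssim B\mu^a,\qquad\|R_\delta\|_{\delta,I}\lesssim B'\lambda^a,\\
\|\dot R_\mu\|_{\mu,(t,T)}\lesssim\mu^{\kappa-1}\bigl(B\lambda^a+\|R_\mu\|'_{\mu,(t-L\mu^s,T)}\bigr).
\end{gather*}
For $\delta=0$, the second condition means that $R_\mu\to0$ as a distribution, and $B'=0$. Then
$\|R_\mu\|_{\mu,(t_0+2L\lambda^s,T)}\lesssim(B\mu^\kappa+B')\lambda^a$.
\end{lemma}

\begin{proof}
Let $I_\rho=(t_0+2L\rho^s,T)$ and $S(\mu)=\sup_{0<\rho\le\lambda}\rho^{-a}\|R_\mu\|'_{\mu,I_\rho}$, which is
bounded. The values $\rho\le\mu$ contribute $O(B)$. For $\rho\ge\mu\ge\nu$, the interval $I_\rho$ extended to
the left by $L\nu^s$ is contained in $I_{2^{-1/s}\rho}$. Hence, by \eqref{e:mono},
\[
\rho^{-a}\|R_\mu\|_{\mu,I_\rho}\lesssim B'+\int_\delta^\mu\nu^{\kappa-1}\bigl(B+S(\nu)\bigr)\,d\nu .
\]
Gronwall's lemma gives $S\lesssim B+B'$. Inserting this into the last display with $\rho=\lambda$ proves the
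claim.
\end{proof}

We also need two facts about a distribution $g$ which vanishes for $t<0$. The first removes the
boundary layer. If $\|g\|_{\mu,(7L\mu^s,T)}\le B\mu^a$ for all $\mu\in[\delta,\lambda]$, then
\begin{equation}\label{e:whitney}
\|g\|_{\lambda,T}\lesssim B\lambda^a+(\delta/\lambda)^s\|g\|_{\delta,T}.
\end{equation}
To see this, cut a test function smoothly into its part in $\{t>7L\lambda^s\}$, layers
$7L\mu^s<t\lesssim\mu^s$ with $\mu=2^{-n}\lambda\ge\delta$, and a last layer $|t|\lesssim\delta^s$. The layer at
scale $\mu$ consists of $O((\lambda/\mu)^d)$ test functions at that scale, so it has weight
$(\mu/\lambda)^s$. The sum converges because $a>-s$.

The second fact is that, for $T'\le T$,
\begin{equation}\label{e:shift}
\|g\|'_{\lambda,T}\le\|g\|'_{\lambda,T'}+C\bigl(1\wedge(T-T')\lambda^{-s}\bigr)\|g\|_{\lambda,T}.
\end{equation}
This follows by comparing a test function with its translate by $T-T'$ into the past, which uses the
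additional derivative in $\|\cdot\|'$.

\begin{proposition}\label{p:stab}
Let $\eps\le\eps_0(M)$ and let $g$ solve \eqref{e:eq} on $[0,T)$, classically if $\eps=0$, with
$[g]_T\le M$. Then, for $\lambda\in[\eps,1]$ and $T'\le T$,
\begin{equation}\label{e:apriori}
\|g\|_{\lambda,T}\lesssim\lambda^{a+\kappa},\qquad[g]_T\le[g]_{T'}+C(T-T')^{\kappa/s}.
\end{equation}
If $\bar g$ is a second such solution, for data which are $\delta$-close to those of $g$, then
\begin{equation}\label{e:stab}
\mathsf d(T):=\sup_{\delta\le\lambda\le1}\lambda^{-a}\|g-\bar g\|'_{\lambda,T}\lesssim\delta^\kappa .
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{l:gron} to \eqref{e:R} with $t_0=2L\lambda^s$, $\delta=\eps$, $B=1$ and $B'=\eps^\kappa$. Its
hypotheses follow from \eqref{e:w} and Lemmas~\ref{l:force} and~\ref{l:small}. For $\eps=0$ we use instead
that $R_\mu\to0$ locally uniformly on $\{0<t<T\}$, and we approximate $T$ from below. We obtain
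\begin{equation}\label{e:Rbound}
\|R_\mu\|_{\mu,(4L\lambda^s,T)}\lesssim\mu^\kappa\lambda^a,\qquad\eps\le\mu\le\lambda\le1 .
\end{equation}
Since $g=\CF_\lambda[w_\lambda]+R_\lambda$, it follows that $\|g\|_{\lambda,(4L\lambda^s,T)}\lesssim\lambda^{a+\kappa}$.
Now use \eqref{e:whitney} with $B=C\lambda^\kappa$. If $\eps>0$, take $\delta=\eps$ and use \eqref{e:small}. If
$\eps=0$, let $\delta\to0$; for a fixed smooth test function the last layer contributes
$O([g]_T\delta^{a+s})$. This proves the first bound in \eqref{e:apriori}, and \eqref{e:shift} gives the
second.

For \eqref{e:stab}, let $B=\mathsf d(T)+\delta$. As in \eqref{e:w},
$|w_{j,\mu}-\bar w_{j,\mu}|_{\mu,(L\mu^s,T)}\lesssim B\mu^{\omega_j}$ for $\mu\ge\delta$. The difference of the
remainders satisfies
\[
\partial_\mu(R-\bar R)=(\CH-\bar\CH)+(\CL-\bar\CL)\bar R+\CL(R-\bar R).
\]
By Lemma~\ref{l:force} and \eqref{e:Rbound}, Lemma~\ref{l:gron} applies to it with $t_0=5L\lambda^s$ and
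$B'=\delta^\kappa$. Adding $\CF-\bar\CF$, we find
\[
\|g-\bar g\|_{\lambda,(7L\lambda^s,T)}\lesssim(B\lambda^\kappa+\delta^\kappa)\lambda^a,\qquad\lambda\ge\delta .
\]
By \eqref{e:whitney} and \eqref{e:apriori}, the same bound holds for $\|g-\bar g\|_{\lambda,T}$. Then
\eqref{e:shift} yields
\[
\mathsf d(T)\le\mathsf d(T')+C(T-T')^{\kappa/s}\mathsf d(T)+C\delta^\kappa .
\]
This also holds with any smaller time in place of $T$. Since $\mathsf d(0)=0$, a bounded number of
small time steps proves \eqref{e:stab}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\bZ$ be the limit provided by Lemma~\ref{l:path}. The sizes of the discretisations are tight.
Hence, almost surely, there is a subsequence $\bZ_i$ of bounded size such that $\bZ_i$ is
$\delta_i$-close to $\bZ$, with $\delta_i\to0$. Fix such a realisation and let $g_i$ be the solutions.
Define
\[
T_*=\sup\{T\le T_0:\liminf\nolimits_i[g_i]_T<\infty\},
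\]
where the norm is infinite after an explosion.

For $\eps>0$, the map $T\mapsto[g]_T$ is continuous by \eqref{e:shift}, and by Lemma~\ref{l:small} there is
no explosion while it stays below a given level, provided that $\eps$ is small. Any strict a priori
improvement of such a bound therefore propagates in time. In particular, \eqref{e:apriori} shows the
following: for every $M$ there is $t_M>0$ such that, for large $i$,
\begin{equation}\label{e:extend}
[g_i]_T\le M\quad\Longrightarrow\quad[g_i]_{(T+t_M)\wedge T_0}\le M+1 .
\end{equation}
Taking $T=0$ gives $T_*>0$.

Let $T<T_*$. Choose $M$ bounding the sizes and infinitely many of the $[g_i]_T$. Consider any
discretisation of size at most $M$ which is $\delta$-close to $\bZ$, with solution $g^\eps$. It is
$2\delta$-close to $\bZ_i$ for large $i$. If $T'\le T$ and $[g^\eps]_{T'}\le M+1$, we use \eqref{e:stab} above
scale $2\delta$ and \eqref{e:apriori} below it to get $[g^\eps]_{T'}\le M+C\delta^\kappa$. For small $\delta$, the
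solution $g^\eps$ therefore exists up to time $T$, and \eqref{e:stab} applies on $[0,T)$.

Applied to the sequence $(g_i)$ itself, this shows that it converges to some $g$, which satisfies the
first bound in \eqref{e:apriori} for all $\lambda>0$. Letting $i\to\infty$ in the general case gives
\[
[g^\eps-g]_T\le C(M)\delta^\kappa .
\]
So $g$ and $T_*$ depend only on $\bZ$. Since $M$ can be increased at will, the first claim follows from
Lemma~\ref{l:path} and tightness.

If $T_*<T_0$ and $[g]_T$ stayed bounded as $T\uparrow T_*$, then so would $\limsup_i[g_i]_T$, and
\eqref{e:extend} would contradict the definition of $T_*$. This proves the second claim. For the third,
note that $T\mapsto[g]_T$ is continuous for classical solutions by \eqref{e:apriori}. The comparison
with the $g_i$ thus applies to them as long as they exist, and the mollified data converge to the
same $\bZ$.
\end{proof}

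\section{Finite difference schemes}\label{s:schemes}

We now specify the schemes of Theorem~\ref{t:intro}. Let $s=2$ and let $\Lambda$ be discrete or
semidiscrete. Let $\partial_t^h$ be the forward difference quotient with step $ch^2$, respectively the time
derivative. Let $\Delta_h$ have symbol $-h^{-2}q(hp)$, where $q$ is a trigonometric polynomial. The scheme is
\emph{consistent} if $q(p)=|p|^2+O(|p|^3)$. It is \emph{stable} if $|1-cq|<1$, respectively
$\operatorname{Re}q>0$, outside $2\pi\Z^d$.

The fields are the components of $\xi^h$ and the functions $D_j^hu_{\pi(j)}$. Here $D_j^h$ is a spatial
difference operator with fixed stencil which approximates the identity ($m_j=0$) or a first derivative
($m_j=1$). The same quantity may be approximated in several ways. The scheme is
\begin{equation}\label{e:scheme}
\partial_t^hu=\Delta_hu+F_0[\phi]+\zeta^h .
\end{equation}
The vectors $(\xi^h,\zeta^h)$ are centred, have moments of all orders, and are normalised like white
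noise. They are i.i.d.\ over the sites of the periodic space-time lattice, or of the periodic spatial
lattice if $D_0=d$. In the semidiscrete case, space-time white noise is $h^{-d/2}\dot B$, with independent
Brownian motions at the sites. If such a noise is multiplicative, we postpone the discussion to
Section~\ref{s:ito}.

Let $u_0\in\mathcal C^\eta$, where $\eta>\omega_j+m_j$ for all the fields $D_j^hu_{\pi(j)}$. Let $u_0^h$ be
obtained from it by the Fourier multiplier $\chi(hp)$, where $\chi$ is a cutoff with small support which
equals $1$ near $0$. Let $P^h$ be the Green's function of $\partial_t^h-\Delta_h$. We start
\eqref{e:scheme} from
\[
u(0)=u_0^h+\bigl(P^h*\Theta(f^\circ+\zeta^h)\bigr)(0).
\]
If $\alpha>-2$ we take $\Theta=\one_+$, so that $u(0)=u_0^h$. Otherwise $\Theta$ is a smooth function of time
which equals $1$ on $[-L^2,\infty)$ and vanishes near $-\infty$.

\begin{proof}[Proof of Theorem~\ref{t:intro}]
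We verify the hypotheses of Theorem~\ref{t:main}.

\emph{Kernels.} Let $P$ be the heat kernel. We claim that $P^h$ has an extension to $\R^{1+d}$, vanishing
for $t\le0$, such that up to any fixed order
\begin{equation}\label{e:heat}
|\partial^k(P^h-P)(z)|\lesssim h|z|^{-d-1-|k|},\qquad|z|\ge Lh .
\end{equation}
By scaling we may take $h=1$. For $t>0$, the spatial Fourier transform $\hat P^1$ equals
$(1-cq)^{t/c-1}$, respectively $e^{-tq}$. On the support of $\chi$ it has the form $b(p)e^{-t\tilde q(p)}$,
with $b(0)=1$ and $\tilde q=|p|^2+O(|p|^3)$. Let $\vartheta(t)$ be smooth, equal to $0$ for $t\le c/2$ and to
$1$ for $t\ge c$. Let $\tilde P$ be the inverse Fourier transform on $\R^d$ of $\vartheta\chi be^{-t\tilde q}$.

After the substitution $p\mapsto p/\sqrt t$, the function $\chi be^{-t\tilde q}$ differs from $e^{-|p|^2}$ by
$O(t^{-1/2})$ in the Schwartz topology. The same holds for the correspondingly rescaled derivatives. So
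$\tilde P$ satisfies \eqref{e:heat}.

On $\Lambda$, the difference $P^1-\tilde P$ has Fourier transform $(1-\vartheta\chi)\hat P^1$. By stability it
decays faster than any power of $|z|$. We extend it with bump functions in the discrete directions. In
continuous time, the extension is smooth to the required order across $t=0$ for $|x|\ge L$, because
$\partial_t^nP^1(0+,\cdot)=\Delta_1^n\delta$ has finite support. This proves \eqref{e:heat}.

Let $\chi_0$ be a space-time cutoff equal to $1$ on $B(0,4L)$, and let $\chi_n$ be its parabolic rescaling
by $2^{-n}$. Set $K^{(n)}=(\chi_n-\chi_{n+1})P^h$ for $0\le n<N$, and $K^{(N)}=\chi_NP^h$. To obtain
$K^{(-1)}$, periodise $(1-\chi_0)P^h$ in space, cut it off after time $T_0$, and multiply it by a spatial
bump whose integer translates sum to one. The kernels $K_j^{(n)}=D_j^hK^{(n)}$ then satisfy
Definition~\ref{d:disc} for every $\beta_j\le2-m_j$, and they converge algebraically by \eqref{e:heat}.

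\emph{Noises.} For the fields $D_j^hu_{\pi(j)}$, take $Y_j^{(n)}=K_j^{(n)}*\zeta^h$ and
$\sigma_j<2-m_j-D_0/2$. For $\xi^h$, take $Y^{(n)}=(\varrho_n-\varrho_{n-1})*\xi^h$ and $\sigma_j<-D_0/2$. Here
$\varrho_{-1}=0$, $\varrho_N=\delta$, and the other $\varrho_n$ are bumps at scale $2^{-n}$, supported in
$\{t>0\}$, with $\int_\Lambda\varrho_n=1$.

The range of dependence is clear. By the Marcinkiewicz--Zygmund inequality, the $L^p$ norm of a linear
functional of the noise is bounded by its $L^2$ norm. This gives \eqref{e:noise}, using Sobolev embedding
for the suprema and $\int_\Lambda(\varrho_n-\varrho_{n-1})=0$ for $n\ge1$. For Brownian $\zeta^h$ and $n=N$, one
integrates by parts in time and uses Doob's inequality.

\emph{Initial condition.} Let $K=\chi_0P^h$ and let $S^h$ be the discrete heat semigroup. Then
\eqref{e:scheme} is equivalent to \eqref{e:eq} with $v_j=\one_+D_j^hv$, where
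\[
v=S_t^hu_0^h+P^h*\Theta(f^\circ+\zeta^h)-K*(f^\circ+\zeta^h).
\]
The first term is given by the multiplier $\chi(hp)e^{-t\tilde q(hp)/h^2}$. On the Littlewood--Paley block
of frequency $2^n$, its norm decays faster than any power of $1+4^nt$. Summing over blocks gives the
required bounds and their convergence.

If $\alpha>-2$, the rest of $v$ equals $K^{(-1)}*(\one_+\zeta^h)-\sum_{n\ge0}K^{(n)}*(\one_{t<0}\zeta^h)$. After
applying $D_j^h$, the $n$th summand satisfies the first bound in \eqref{e:noise}, and it vanishes for
$t\gtrsim4^{-n}$. Since $\omega_j<\sigma_j$ and $\omega_j\le0$, a union bound gives the fourth item of
Definition~\ref{d:disc}. If $\alpha\le-2$, the rest of $v$ is a smooth kernel applied to
$\Theta(f^\circ+\zeta^h)$, and Proposition~\ref{p:stoch} controls $f^\circ$.

\emph{Convergence.} For fixed $n$, the linear functionals of the noise above converge jointly in law,
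by the central limit theorem and the moment bounds on their derivatives. For cell averages, the errors
are Wiener integrals of functions with $L^2$ norm $O(h2^{Cn})$, so the convergence is algebraic.
\end{proof}

\begin{remark}
For $\Phi^4_3$ one has $\sigma=-\frac12-$, and the lowest degree is $-\frac32-$, which exceeds
$-D_0/2=-\frac52$. All $u_0\in\mathcal C^\eta$ with $\eta>-\frac23$ are allowed. For generalised KPZ systems in
$d=1$ and the generalised parabolic Anderson model in $d=3$, the lowest degree apart from the noise is
$-1-$, which exceeds $-D_0/2=-\frac32$. All $\eta>0$ are allowed. Nonlinearities of Yang--Mills type
$u\nabla u+u^3$ in $d=3$ are covered by the case $\alpha\le-2$.
\end{remark}

\subsection{It\^o equations}\label{s:ito}

It remains to treat semidiscrete generalised KPZ systems. Here $d=1$, $\alpha>-2$, and $F$ is affine in
$\xi^h=h^{-1/2}\dot B$, which has regularity $\sigma<-\frac32$. Any additive noise is absorbed into $\xi^h$,
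so that $v$ is deterministic. The piece $Y^{(N)}$ is now not a function, and products with it are taken
in the It\^o sense.

\begin{proposition}
Theorem~\ref{t:main} remains true for these schemes.
\end{proposition}

\begin{proof}
The boundedness of $Y^{(N)}$ was used only to define and bound $W_\eps^\tau$, and in Lemma~\ref{l:small}. We
replace the supremum norms there as follows. Call $A=A_0+A_1\cdot\xi^h$, with adapted coefficients, a
\emph{differential}, and set
\[
\tn A\tn_p=\sup_z\bigl(\|A_0(z)\|_p+\eps^\sigma\|A_1(z)\|_p\bigr).
\]
Integration by parts in time and the Burkholder--Davis--Gundy inequality give
\begin{equation}\label{e:bdg}
\Bigl\|\sup_{B(z,L\eps)}|K_j^{(N)}*A|\Bigr\|_p\lesssim\eps^{\beta_j}\tn A\tn_p,\qquad
\bigl\|\|A\|_{\eps,z}\bigr\|_p\lesssim\tn A\tn_p .
\end{equation}
Note that $\tn Y^{(N)}\tn_p\lesssim\eps^\sigma$.

A vertex carries at most one leg. Moreover, no leg can be added to a tree of negative degree, since the
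result would have degree less than $-\frac32$, contrary to Assumption~\ref{a:sub}. So in \eqref{e:W} and
\eqref{e:Flambda}, no factor $\xi^h$ occurs at a vertex of a counterterm, and at most one occurs at any
other vertex. For $\lambda\le\eps$, every product is therefore that of an adapted process and one
differential. By \eqref{e:bdg} and H\"older's inequality, our bounds at these scales hold for the norms
$\tn\cdot\tn_p$.

In particular, by Fourier expansion of the test function, $W_\eps^\tau$ is a random distribution with the
bound required in Proposition~\ref{p:stoch}. For $\lambda>\eps$ we define $W_\lambda^\tau$ by \eqref{e:flow}.
Proposition~\ref{p:stoch} and, for $\lambda\ge\eps$, Lemma~\ref{l:path} follow as before.

Evaluating the distribution $W_\eps^\tau$ at a product of smooth adapted processes $\varphi_i$ gives the
corresponding iterated It\^o integral. Indeed, approximate each $\varphi_i$ in $\mathcal C^r$ by Riemann sums
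for $\int\varphi_i(t')\varrho(t-t')\,dt'$, with mollifiers $\varrho$ supported in $\{t>0\}$. For these sums, the
random coefficients can be taken out of all stochastic integrals, and both sides pass to the limit in
probability. The It\^o and pathwise definitions of $R_\eps$ thus agree.

Fix $M$. Let $T_M\le T_0$ be the first time at which $[g]_t$ reaches $M$ or some $|K_j^{(N)}*g|$ reaches
$\eps^{\omega_j}$. Before this stopping time, $|w_{j,\lambda}|\lesssim\eps^{\omega_j}$ for $\lambda\le\eps$, with a
deterministic constant, so there is no explosion. Lemma~\ref{l:force} and the iteration in
Lemma~\ref{l:small} give
\[
\tn\one_{t<T_M}g\tn_p\lesssim\eps^{a+2\kappa},\qquad
\tn\one_{L\eps^2<t<T_M}R_\eps\tn_p\lesssim\eps^{2\kappa}.
\]
By \eqref{e:bdg} and a union bound, with probability tending to one, \eqref{e:small} holds up to time
$T_M$ and $|K_j^{(N)}*g|\le\eps^{a+\beta_j+\kappa}<\eps^{\omega_j}$. The second stopping condition is then not
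triggered, so the conclusion of Lemma~\ref{l:small} holds on this event. Along a subsequence, these
events almost surely occur eventually for every integer $M$. The proof of Theorem~\ref{t:main} now
applies unchanged.
\end{proof}

\end{document}
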